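\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\title{Monochromatic cycle partitions of $r$-coloured graphs with independence number $\alpha$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
S\'ark\"ozy raised the problem of determining how many monochromatic cycles are needed to partition the vertex set of an $r$-edge-coloured graph with independence number $\alpha$, and showed that $O(\alpha^2r^2\log(\alpha r))$ cycles are enough.

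\medskip\noindent
We prove that $O(\alpha r\log r)$ cycles are enough. This is best possible up to an absolute constant, for all $\alpha$ and $r$ simultaneously. The bound holds for graphs of every order, and it only requires that each vertex sees at most $r$ colours. We also answer a question of Letzter about partitions of dense $3$-coloured graphs into three monochromatic paths.
\end{abstract}

\section{Introduction}

\subsection{History}

Two classical theorems bound the number of cycles in a vertex partition independently of the order of the graph. (As usual, the empty set, single vertices and edges count as cycles.) The first is due to P\'osa \cite{posa}: every graph $G$ can be partitioned into at most $\alpha(G)$ cycles, where $\alpha(G)$ is the independence number. The second is due to Erd\H{o}s, Gy\'arf\'as and Pyber \cite{egp}: every $r$-edge-coloured complete graph can be partitioned into $O(r^2\log r)$ monochromatic cycles.

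The second theorem has been studied intensively. For $r=2$, a red cycle and a blue cycle suffice, as conjectured by Lehel and proved by Bessy and Thomass\'e \cite{bt}. For general $r$, Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy and Szemer\'edi \cite{grss} used the Regularity Lemma to lower the bound to $100r\log r$, provided that the complete graph is large in terms of $r$. Erd\H{o}s, Gy\'arf\'as and Pyber had conjectured that $r$ cycles suffice. Pokrovskiy \cite{pok} disproved this for $r\ge3$, and recently Li and Wang \cite{lw} showed that $(1-o(1))r\log\log r$ cycles may be needed.

\subsection{Conjectures and progress}

A central aim in the area is to understand what happens when the host graph is not complete. There are two main ways of measuring its distance from a complete graph.

One is the minimum degree. Letzter \cite{letzter}, confirming a conjecture of Balogh, Bar\'at, Gerbner, Gy\'arf\'as and S\'ark\"ozy \cite{bbggs} for large $n$, showed that the conclusion of Lehel's conjecture holds for $n$-vertex graphs with minimum degree at least $3n/4$. She asked for versions with more colours. General bounds of this kind were obtained by Kor\'andi, Lang, Letzter and Pokrovskiy \cite{kllp} and by Di Braccio and Patel \cite{dp}.

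The other is the independence number, and here much less was known. Let $c(r,\alpha)$ be the least $t$ such that every $r$-edge-coloured graph with independence number at most $\alpha$ can be partitioned into at most $t$ monochromatic cycles. S\'ark\"ozy \cite{sarkozy} united the two classical theorems by proving that
\[
c(r,\alpha)\le 25(\alpha r)^2\log(\alpha r),
\]
and conjectured that $c(r,\alpha)=\alpha r$. Balogh et al.\ \cite{bbggs} proved an approximate version of this for $r=2$, in which $o(n)$ vertices may stay uncovered. The examples in \cite{pok,lw} rule out the exact formula. They leave open the principle behind it, namely that a graph with independence number $\alpha$ should be not much harder to partition than $\alpha$ disjoint cliques.

A colouring is a \emph{local $r$-colouring} if every vertex is incident with edges of at most $r$ colours; the total number of colours is unrestricted. Conlon and Stein \cite{cs} extended the bound $O(r^2\log r)$ to local $r$-colourings of complete graphs. For large complete graphs this was improved to $O(r^2)$ by Lang and Stein \cite{ls} and to $O(r\log r)$ by S\'ark\"ozy \cite{sarkozylocal}.

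\subsection{The main result}

We solve S\'ark\"ozy's problem up to an absolute constant factor. From now on logarithms are to base $2$.

\begin{thm}\label{thm_main}
There is an absolute constant $C$ such that, for every $r\ge2$, every locally $r$-coloured graph $G$ can be partitioned into at most $C\,\alpha(G)\,r\log r$ monochromatic cycles.
\end{thm}

Our proof gives $C=10^{14}$. An example in Section~\ref{sec_examples} shows that only the constant can be improved, even for ordinary $r$-colourings. Thus
\[
c(r,\alpha)=\Theta(\alpha r\log r)\qquad\text{uniformly in } r\ge2 \text{ and } \alpha\ge1 .
\]
In particular $c(r,\alpha)=\Theta(\alpha\cdot c(r,1))$, so the principle above is true up to a constant factor.

A graph with bounded independence number may have parts of wildly different sizes, and it may be sparse when $\alpha$ is large. So the Regularity Lemma is not available, and we cannot afford any loss that depends on the density. Our main tool is the following theorem, which has no density assumption at all.

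\begin{thm}\label{thm_nbhd}
Let $G$ be a locally $r$-coloured bipartite graph with parts $A$ and $W$. Then, for all but at most $10^{16}r^5|W|$ vertices $v\in A$, the neighbourhood of $v$ can be covered by at most $r$ vertex-disjoint monochromatic cycles.
\end{thm}

For complete bipartite graphs, Theorem~\ref{thm_nbhd} says that $r$ disjoint cycles cover $W$ whenever $|A|>10^{16}r^5|W|$. One-sided covers of complete bipartite graphs were introduced in \cite{egp}, and a bound linear in $r$ was obtained for large graphs in \cite{onesided}.

Finally, Pokrovskiy \cite{pok} proved that every $3$-coloured complete graph can be partitioned into three monochromatic paths. Letzter \cite{letzter} asked for the least $c$ such that this stays true under the condition $\delta(G)\ge cn$. We show in Section~\ref{sec_examples} that no $c<1$ works.

\section{Sharpness examples}\label{sec_examples}

This section is independent of the rest of the paper.

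\subsection{The bound in Theorem~\ref{thm_main}}

By taking disjoint unions we have $c(r,\alpha)\ge\alpha\cdot c(r,1)$. Hence the result of Li and Wang \cite{lw} shows that Theorem~\ref{thm_main} is sharp up to a factor $O(\log r/\log\log r)$. The next proposition removes this factor.

\begin{prop}\label{prop_lower}
For large $k$, there are arbitrarily large complete graphs, coloured with $5k^3$ colours, which cannot be partitioned into at most $\frac16k^3\log k$ monochromatic cycles. Consequently, $c(r,\alpha)\ge\frac1{100}\alpha r\log r$ for all large $r$ and all $\alpha$.
\end{prop}

\begin{proof}
We first colour an auxiliary complete bipartite graph with parts $P$ and $P'$. The elements of $P$ are the pairs $(a,\pi)$, where $a\in[k]$ and $\pi=(\pi_1,\dots,\pi_{2k})$ is a sequence of injections $[k]\to[2k]$. The elements of $P'$ are the pairs $(\phi,\psi)$, where $\phi:[k]\to[2k]$ is an injection and $\psi:[k]\to[k]$ is any map. The edge between $(a,\pi)$ and $(\phi,\psi)$ has \emph{label} $(a,p,b,c)$, where
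\[
p=\phi(a),\qquad b=\psi(a),\qquad c=\pi_p(b),
\]
and it has colour $(p,c)$. By injectivity, the label of an edge is determined by its colour together with either one of its ends.

\begin{claim}\label{claim_labels}
Let $\Lambda$ be a set of $\lambda$ labels and let $\{S,S'\}=\{P,P'\}$. There exist $Y\subseteq S$ and $Z\subseteq S'$, with $|Y|\ge4^{-\lambda/k^2}|S|$ and $|Z|\le2\lambda k^{-3}|S'|$, such that every edge with label in $\Lambda$ and one end in $Y$ has its other end in $Z$.
\end{claim}

\begin{proof}
Let $\lambda_a$ and $\lambda_{apb}$ be the numbers of labels in $\Lambda$ that begin with $a$ and with $(a,p,b)$, respectively. We use the inequality $1-x\ge4^{-x}$ for $0\le x\le1/2$.

Suppose that $S=P$. Call $(a,p,b)$ heavy if $\lambda_{apb}>k/2$. Let $Z$ consist of the pairs $(\phi,\psi)$ for which some triple $(a,\phi(a),\psi(a))$ is heavy. Then $|Z|/|P'|\le(2\lambda/k)/(2k^2)$. Let $Y$ consist of the pairs $(a,\pi)$ such that $(a,p,b,\pi_p(b))\notin\Lambda$ whenever $(a,p,b)$ is not heavy. If the values of a random $\pi$ are revealed one by one, each is uniform among at least $k$ options. So, given $a$, the probability that $(a,\pi)\in Y$ is at least $\prod(1-\lambda_{apb}/k)\ge4^{-\lambda_a/k}$, the product being over non-heavy triples beginning with $a$. Averaging over $a$ and using convexity gives the bound on $|Y|$.

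Suppose that $S=P'$. Call $a$ heavy if $\lambda_a>k^2/2$, and let $Z$ consist of the pairs $(a,\pi)$ with $a$ heavy. Then $|Z|/|P|\le2\lambda/k^3$. Let $Y$ consist of the pairs $(\phi,\psi)$ such that, for every non-heavy $a$, no label in $\Lambda$ begins with $(a,\phi(a),\psi(a))$. If the pairs $(\phi(a),\psi(a))$ are revealed one by one, each is uniform among at least $k^2$ options. Hence $|Y|/|P'|\ge\prod(1-\lambda_a/k^2)\ge4^{-\lambda/k^2}$, the product being over non-heavy $a$.
\end{proof}

Take disjoint sets $V_1,\dots,V_k$ of the same size $N$. Give each $x\in V_i$ a vector $(x_1,\dots,x_k)$, with $x_j\in P'$ for $j<i$, with $x_i\in\mathbb Z_{k^3}$, and with $x_j\in P$ for $j>i$, so that all such vectors occur equally often. For $x\in V_i$ and $y\in V_j$ with $i<j$, colour $xy$ by the pair consisting of $i+j \bmod k$ and the colour of $x_jy_i$ in the auxiliary graph. For $x,y\in V_i$, colour $xy$ by $x_i+y_i\in\mathbb Z_{k^3}$. This uses at most $4k^3+k^3$ colours. A monochromatic cycle either lies inside one set $V_i$ and involves at most two values of $x_i$, or alternates between two of the sets and has the same label on all of its edges.

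Suppose that there is a partition into at most $\frac16k^3\log k$ monochromatic cycles. Some $V_i$ meets at most $\frac13k^2\log k$ of them. For $j\ne i$, apply Claim~\ref{claim_labels} to the labels of the cycles between $V_i$ and $V_j$, where $S$ is the part containing the $j$th coordinates of vertices in $V_i$. Call the resulting sets $Y_j$ and $Z_j$. Let $Y$ be the set of $x\in V_i$ such that $x_j\in Y_j$ for all $j\neq i$ and the value $x_i$ occurs on none of the cycles inside $V_i$. Then
\[
|Y|\ge\Big(1-\frac{2\log k}{3k}\Big)4^{-(\log k)/3}N\ge\tfrac12k^{-2/3}N.
\]
Orient the cycles. The successors of the vertices of $Y$ are distinct, and each is a vertex $y\in V_j$ with $y_i\in Z_j$ for some $j\ne i$. There are at most $\frac{2\log k}{3k}N$ such vertices, a contradiction for large $k$. The last assertion follows by taking $k=\lfloor(r/5)^{1/3}\rfloor$.
\end{proof}

\subsection{Three paths in almost complete graphs}

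The following example answers Letzter's question.

\begin{prop}
For every $n\ge11$ there is a $3$-coloured graph on $n$ vertices with minimum degree $n-9$ that cannot be partitioned into three monochromatic paths.
\end{prop}

\begin{proof}
Split the vertices into sets $A_1,A_2,P,\{x\},\{y\}$, where $|P|=7$ and $|A_1|,|A_2|$ differ by at most one. Join all pairs except those inside $P\cup\{x,y\}$. Colour blue the edges inside $A_1\cup P$ and those from $x$ to $A_2$. Colour green the edges inside $A_2\cup P$ and those from $x$ to $A_1$. Colour red the edges between $A_1$ and $A_2$ and the edges at $y$.

No monochromatic path meets two of the sets $P,\{x\},\{y\}$. So in a partition into three paths, one path contains $P$, another contains $x$ and the third contains $y$. By symmetry, we may assume that the first path is blue, so it has at least six vertices in $A_1$ and none in $A_2$. The second lies in a star, so it has at most two vertices in $A_2$. The third has at most two more vertices in $A_2$ than in $A_1$. Hence $|A_1|-|A_2|\ge2$, a contradiction.
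\end{proof}

\section{Outline of the proof and structure of the paper}

P\'osa's theorem is proved by finding a cycle that contains a vertex and all of its neighbours, since removing such a cycle lowers the independence number. We prove the following coloured substitute.

\begin{thm}\label{thm_step}
Let $r\ge2$ and let $G$ be a locally $r$-coloured graph with at least one vertex. There is a non-empty independent set $I$ such that $I\cup N(I)$ can be covered by at most $10^{14}|I|\,r\log r$ vertex-disjoint monochromatic cycles.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Remove the cycles given by Theorem~\ref{thm_step} and call the remaining graph $G'$. Every independent set of $G'$ can be extended by $I$, so $\alpha(G')\le\alpha(G)-|I|$. The result follows by induction on $\alpha(G)$.
\end{proof}

To prove Theorem~\ref{thm_step}, we locate the part of $G$ where long monochromatic cycles are scarcest. If it has density about $1/a$, we set aside $\Theta(a)$ absorbers in it, with few edges between them. They contain a reservoir $A$ whose vertices may later be used freely. We then remove longest monochromatic cycles greedily from the rest of $G$. After $O(ar\log r)$ steps the uncovered set $W$ is much smaller than $A$.

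We cannot hope to absorb $W$, which may have no neighbours in $A$. Instead, we pick $\Theta(a)$ random vertices of $A$ and use Theorem~\ref{thm_nbhd} to cover their neighbours in $W$. A constant proportion of these vertices form the set $I$. The absorbers then cover what remains of themselves, apart from some vertices that have no neighbour in $I$.

Theorem~\ref{thm_nbhd} is proved by a percolation argument. We measure the cost of joining two vertices by the density at which a random set of vertices is likely to contain a path between them. A differential inequality shows that, for most $v\in A$, the pairs in each monochromatic neighbourhood of $v$ are very cheap on average. A packing lemma shows that connections of small total cost can be made disjointly, even when they have different colours.

\subsection{Structure of the paper}
Sections~\ref{sec_notation} and~\ref{sec_extremal} contain notation and some extremal results. The packing lemma and the percolation estimate are proved in Section~\ref{sec_random}, and Theorem~\ref{thm_nbhd} is deduced in Section~\ref{sec_nbhd}. We construct absorbers in Section~\ref{sec_absorbers} and prove Theorem~\ref{thm_step} in Section~\ref{sec_step}. Section~\ref{sec_conclusion} lists some open problems.

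\section{Notation}\label{sec_notation}

We write $|G|$, $e(G)$ and $\Delta(G)$ for the order, number of edges and maximum degree of $G$. For a set $S$ of vertices, $G[S]$ is the induced subgraph and $N(S)$ is the set of vertices with a neighbour in $S$. For disjoint $S$ and $T$, the bipartite graph between them is $G[S,T]$. For arbitrary $S$ and $T$, we let $e(S,T)$ be the number of ordered adjacent pairs in $S\times T$. The \emph{interior} of a path is the set of its vertices other than its ends.

For a finite set $\Omega$, we write $\Omega_p$ for a random subset that contains each element independently with probability $p$. A family $\F$ of subsets of $\Omega$ is \emph{increasing} if it is closed under taking supersets. Its \emph{threshold} $\theta(\F)$ is the least $p$ with $\Prob(\Omega_p\in\F)\ge1/2$, and the empty family has threshold $1$. By considering a union of $j$ independent copies of $\Omega_{\theta(\F)}$, we see that for every integer $j\ge0$,
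\begin{equation}\label{eq_boost}
\Prob(\Omega_p\notin\F)\le2^{-j}\qquad\text{whenever } j\,\theta(\F)\le p<1.
\end{equation}

\section{Extremal results}\label{sec_extremal}

\begin{obs}\label{obs_local}
A locally $r$-coloured graph with average degree $d>0$ has a monochromatic subgraph with average degree at least $d/r$.
\end{obs}

Indeed, the colour classes, with their isolated vertices removed, contain every edge once and every vertex at most $r$ times.

We use Dirac's theorem \cite{dirac}, that a graph on $N\ge3$ vertices with minimum degree at least $N/2$ is Hamiltonian, and the following two results.

\begin{thm}[Erd\H{o}s and Gallai \cite{eg}]\label{thm_eg}
A graph with no cycle on more than $\ell$ vertices has average degree at most $\ell$.
\end{thm}

\begin{thm}[Bondy and Simonovits \cite{bs}]
For every integer $j\ge2$, a graph on $N$ vertices with more than $100jN^{1+1/j}$ edges contains a cycle of length $2j$.
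\end{thm}

The AM--GM inequality gives $jN^{1/j}\le2\sqrt N+j-2$, so we have the following consequence.

\begin{cor}\label{cor_bs}
For every integer $j\ge2$, a graph on $N$ vertices with more than $100N(2\sqrt N+j)$ edges contains a cycle of length $2j$.
\end{cor}

We also need that a graph without long cycles has a small dense subgraph. For related uses of depth-first search, see Krivelevich \cite{kriv}.

\begin{lem}\label{lem_dfs}
Let $F$ be a graph with average degree at least $d$ and no cycle on more than $\ell$ vertices. Then $F$ has a subgraph on at most $2\ell$ vertices with average degree at least $d/6$.
\end{lem}

\begin{proof}
We may assume that $|F|>2\ell$. Run depth-first search on $F$. It takes $2|F|$ steps, as each vertex is pushed onto the stack once and popped once. The stack always forms a path, and a vertex is popped only when it has no unvisited neighbour. So when a vertex is about to be pushed, all its visited neighbours are on the stack. They are among the top $\ell$ vertices, because there is no long cycle.

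Assign each edge to the step at which its later end is pushed. Divide the steps into at most $3|F|/\ell$ intervals of at most $\ell$ steps each. Some interval is assigned at least $d\ell/6$ edges. Suppose that it contains $j$ pushes, and hence at most $\ell-j$ pops. Each end of one of these edges is either one of the $j$ pushed vertices, or one of the top $2\ell-j$ vertices of the stack at the start of the interval. So at most $2\ell$ vertices span at least $d\ell/6$ edges.
\end{proof}

\section{Random sets and connecting paths}\label{sec_random}

\subsection{Disjoint members of increasing families}

Finding disjoint sets by randomly partitioning the ground set is a familiar idea, used for example in \cite{alwz}. Statements close to the next lemma are also studied in fair division, under the name of quantile shares \cite{bfhn}. What matters for us is that the hypothesis does not depend on the number of families.

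\begin{lem}\label{lem_packing}
Let $\F_1,\dots,\F_m$ be increasing families of subsets of a finite set $\Omega$, with $\sum_i\theta(\F_i)<1/16$. Then there are pairwise disjoint sets $F_i\in\F_i$, $i\in[m]$.
\end{lem}

\begin{proof}
Write $\theta_i=\theta(\F_i)$. Split $\Omega$ into zones $\Omega^1,\Omega^2,\dots$ by placing each element independently in $\Omega^j$ with probability $2^{-j}$. We proceed in rounds, starting with all indices \emph{unserved}.

In round $j$, each unserved index $i$ makes the request $x_{ij}=2j2^j\theta_i$. If the requests add up to more than $1$, we abort. Otherwise we hand out the elements of $\Omega^j$ independently, each to at most one index, so that an element goes to an unserved index $i$ with probability $x_{ij}$. If the set that $i$ receives in this round belongs to $\F_i$, we call it $F_i$, and $i$ becomes served.

Let $E_{ij}$ be the event that round $j$ is completed and $i$ is still unserved. Let $E_{i0}$ be the sure event. We claim that $\Prob(E_{ij})\le4^{-j}$. If $x_{ij}>1$ then $E_{ij}$ is impossible. Otherwise, given the zones and the earlier rounds, the probability of $E_{ij}$ is at most the probability that $(\Omega^j)_{x_{ij}}\notin\F_i$, which depends only on $\Omega^j$. Unconditionally, $(\Omega^j)_{x_{ij}}$ is distributed as $\Omega_{2j\theta_i}$, so the claim follows from \eqref{eq_boost}.

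By Markov's inequality, the probability that we ever abort is at most
\[
\sum_{j\ge1}\sum_i x_{ij}\,\Prob(E_{i,j-1})\le\sum_{j\ge1}8j2^{-j}\sum_i\theta_i=16\sum_i\theta_i<1.
\]
By the claim, the probability that we never abort but some index is never served is $0$. So with positive probability all indices are served.
\end{proof}

\subsection{Connecting the neighbours of a typical vertex}

Let $F$ be a bipartite graph with parts $A$ and $W$. For distinct $x,y\in W$, let $\cP(x,y)$ be the family of subsets of $V(F)$ that contain the interior of an $x$--$y$ path. Let $\theta(x,y)$ be its threshold, which is positive because $x$ and $y$ are not adjacent.

The next lemma is in the spirit of the theorem of Bencz\'ur and Karger \cite{bk} that the reciprocals of the edge strengths of a graph add up to less than its order.

\begin{lem}\label{lem_percolation}
Let $0<\eps\le1$. All but at most $50|W|/\eps^2$ vertices $v\in A$ satisfy
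\begin{equation}\label{eq_cheap}
\sum_{\{x,y\}\subseteq N(v)}\theta(x,y)\le\eps|N(v)|.
\end{equation}
\end{lem}

\begin{proof}
For $v\in A$, let $\beta_v(p)$ be the probability that $v$ has neighbours in two different components of $F[Z\setminus\{v\}]$, where $Z=V(F)_p$. The lemma follows from the next two claims.

\begin{claim}
$\displaystyle\sum_{v\in A}\int_0^1\frac{\beta_v(p)}p\,dp\le|W|$.
\end{claim}

\begin{proof}
Let $Z$ contain each vertex of $W$ with probability $p$ and each vertex of $A$ with probability $q$, independently. For $x\in W$, let $n_x(Z)$ be the number of vertices of $W$ in the component of $x$ in $F[Z\cup\{x\}]$. Consider the polynomial
\[
\Phi(p,q)=\sum_{x\in W}\E\,\frac1{n_x(Z)}.
\]
As $n_x(Z)$ is increasing in $Z$, we have $\partial\Phi/\partial p\le0$.

Let $\kappa(Z)$ be the number of components of $F[Z]$ that meet $W$. Then $\kappa(Z)=\sum_{x\in Z\cap W}1/n_x(Z)$, and $n_x(Z)$ does not depend on whether $x\in Z$. Hence $\E\kappa(Z)=p\,\Phi(p,q)$. Adding a vertex $v\in A$ to $Z$ never increases $\kappa$, and it decreases $\kappa$ if $v$ has neighbours in two components. Differentiating with respect to $q$ (the Margulis--Russo formula), we obtain at $q=p$ that
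\[
p\,\frac{\partial\Phi}{\partial q}=\sum_{v\in A}\E\big[\kappa(Z\cup\{v\})-\kappa(Z\setminus\{v\})\big]\le-\sum_{v\in A}\beta_v(p).
\]
Thus $\frac{d}{dp}\Phi(p,p)\le-\sum_v\beta_v(p)/p$. Now integrate, using $\Phi(0,0)=|W|$ and $\Phi(1,1)\ge0$.
\end{proof}

\begin{claim}
If $v$ violates \eqref{eq_cheap}, then $\displaystyle\int_0^1\frac{\beta_v(p)}p\,dp\ge\frac{\eps^2}{50}$.
\end{claim}

\begin{proof}
Put $d=|N(v)|$, so $d\ge2$. For $0<p<1$, call a pair $\{x,y\}\subseteq N(v)$ \emph{$p$-bad} if $\theta(x,y)>p$. Let $b(p)$ be the number of $p$-bad pairs. Then $b$ is non-increasing, $b(p)\le d^2/2$, and $\int_0^1b(p)\,dp>\eps d$.

Let $Z=V(F)_p$ and $\mu=p^2b(p)$. Let $X$ count the $p$-bad pairs contained in $Z$, and let $Y\le X$ count those among them for which $Z\notin\cP(x,y)$. The last event does not depend on whether $x$ and $y$ lie in $Z$, so $\E Y\ge\mu/2$. Each pair intersects at most $2d$ others, so $\E Y^2\le\E X^2\le\mu(1+2pd+\mu)$. By the Cauchy--Schwarz inequality,
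\begin{equation}\label{eq_second}
\beta_v(p)\ge\Prob(Y>0)\ge\frac{\mu}{4(1+2pd+\mu)}.
\end{equation}

Suppose first that $p_0b(p_0)>d$ for some $p_0$. Then $p_0d>2$. For $p_0/2\le p\le p_0$ we have $\mu\ge pd/2\ge1/2$, so \eqref{eq_second} gives $\beta_v(p)\ge1/28$. The integral is then at least $(\ln2)/28>1/50$.

Otherwise $\mu\le pd$ for all $p$. For $p\ge\eps/d$ we then have $1+2pd+\mu\le4pd/\eps$, and so
\[
\int_0^1\frac{\beta_v(p)}p\,dp\ge\frac{\eps}{16d}\int_{\eps/d}^1b(p)\,dp\ge\frac\eps{16d}\Big(\eps d-\frac{\eps d}2\Big)=\frac{\eps^2}{32}.\qedhere
\]
\end{proof}
This completes the proof of Lemma~\ref{lem_percolation}.
\end{proof}

\section{Covering a neighbourhood}\label{sec_nbhd}

We would like to arrange each monochromatic neighbourhood of $v$ in a cheap cyclic order, and join consecutive vertices using Lemma~\ref{lem_packing}. The difficulty is that a connecting path may pass through other neighbours of $v$. We therefore confine the paths to a small random set $R$. Each neighbour in $R$ is made optional, by placing it at the tip of a triangle, as in the triangle cycles of \cite{egp}.

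\begin{proof}[Proof of Theorem~\ref{thm_nbhd}]
Put $\eps=10^{-7}r^{-2}$. For a colour $c$ and distinct $x,y\in W$, let $\cP_c(x,y)$ be the family of subsets of $V(G)$ that contain the interior of an $x$--$y$ path of colour $c$. Let $\theta_c(x,y)$ be its threshold.

Apply Lemma~\ref{lem_percolation} to each colour class, after removing its isolated vertices (which does not affect the thresholds). Each vertex of $W$ takes part in at most $r$ applications. So all but at most $50r|W|/\eps^2\le10^{16}r^5|W|$ vertices $v\in A$ satisfy
\[
\sum_{\{x,y\}\subseteq N_c}\theta_c(x,y)\le\eps n_c\qquad\text{for every colour }c,
\]
where $N_c$ is the neighbourhood of $v$ in colour $c$ and $n_c=|N_c|$. Fix such a vertex $v$. From now on $c$ ranges over the at most $r$ colours with $n_c\ge1$.

\subsection*{Choosing the set $R$}
Let $\rho=1/(30r)$ and $R=V(G)_\rho$. For distinct $x,y\in N_c$, let $\theta'(x,y)$ be the threshold, on the ground set $R$, of the family of subsets of $R$ that belong to $\cP_c(x,y)$. If $\theta'(x,y)>p$, then, given $R$, we have $R_p\notin\cP_c(x,y)$ with probability more than $1/2$. Since $R_p$ is distributed as $V(G)_{\rho p}$, it follows from \eqref{eq_boost} that
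\[
\E\,\theta'(x,y)=\int_0^1\Prob\big(\theta'(x,y)>p\big)\,dp\le2\int_0^\infty2^{-\lfloor\rho p/\theta_c(x,y)\rfloor}dp=\frac{4\theta_c(x,y)}\rho.
\]
Hence the random variable
\[
\sigma=\sum_c\frac1{n_c}\sum_{\{x,y\}\subseteq N_c}\theta'(x,y)
\]
has expectation at most $120r^2\eps$. By Markov's inequality, $\sigma>240r^2\eps$ has probability at most $1/2$. Likewise, the probability that $|N_c\cap R|>n_c/10$ for some $c$ is at most $10\rho r=1/3$. So we may fix $R$ such that
\[
80\sigma\le1/500\qquad\text{and}\qquad|N_c\cap R|\le n_c/10\ \text{ for all }c.
\]
We call the vertices of $N(v)\cap R$ \emph{tips}.

\subsection*{Choosing the pairs to be joined}
For $x\in N_c$ put $w(x)=\frac{10}{n_c}\sum_{y\in N_c\setminus\{x\}}\theta'(x,y)$, so that $\sum_{x\in N(v)}w(x)=20\sigma$. Let $\Gamma_c$ be the graph on $N_c$ in which $xy$ is an edge if $\theta'(x,y)\le w(x)+w(y)$. By the definition of $w$, each vertex of $\Gamma_c$ is non-adjacent to fewer than $n_c/10$ others.

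We choose a spanning cycle $Q_c$ of $\Gamma_c-R$. If $n_c\le9$, then $\Gamma_c$ is complete and has no tips. Here we take $Q_c$ to be a single vertex if $n_c=1$, two parallel edges if $n_c=2$, and any Hamilton cycle otherwise. If $n_c\ge10$, then $\Gamma_c-R$ has $n'\ge0.9n_c$ vertices and minimum degree at least $n'-n_c/5\ge n'/2$, so Dirac's theorem applies.

A tip $x\in N_c$ is adjacent in $\Gamma_c$ to both ends of at least $0.9n_c-0.2n_c$ edges of $Q_c$. So we may give each tip its own such edge, called its \emph{base}. The base and the two \emph{side} edges joining it to $x$ form the \emph{triangle} of $x$.

Let $M$ be the multigraph formed by all the cycles $Q_c$ and all side edges. Its maximum degree is at most $4$, so
\[
\sum_{e\in E(M)}\theta'(e)\le4\sum_xw(x)\le1/500.
\]
Let $q(x)$ be the sum of $\theta'$ over the triangle of $x$. List the tips of all colours as $x_1,x_2,\dots$ so that $q(x_1)\ge q(x_2)\ge\cdots$. The triangles are edge-disjoint, so $\sum_jq(x_j)\le1/500$, and therefore $j\,q(x_j)\le1/500$ for every $j$.

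\subsection*{Building the cycles}
For an edge $e=xy$ of $M$ inside $N_c$, define an increasing family $\F_e$ of subsets of $R$ as follows. If $e$ is not in the triangle of any tip, $\F_e$ consists of the sets $Z\subseteq R$ in $\cP_c(x,y)$, so that $\theta(\F_e)=\theta'(e)$. If $e$ is in the triangle of $x_j$, then $\F_e$ consists of the sets $Z\subseteq R$ with $Z\setminus\{x_1,\dots,x_j\}\in\cP_c(x,y)$. In this case, for $p=2q(x_j)$, inequality \eqref{eq_boost} gives
\[
\Prob(R_p\notin\F_e)\le\tfrac14+jp\le\tfrac12,
\]
so $\theta(\F_e)\le2q(x_j)$. Altogether $\sum_e\theta(\F_e)\le7/500<1/16$.

By Lemma~\ref{lem_packing}, we can join the ends of each edge $e$ of $M$ by a path $P_e$ of the corresponding colour, with the following two properties. The interiors of the paths are pairwise disjoint subsets of $R$. If $e$ is in the triangle of $x_j$, then the interior of $P_e$ avoids $x_1,\dots,x_j$.

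We now select some of these paths. First select $P_e$ for every edge $e$ that is not in the triangle of a tip. Then consider $j=1,2,\dots$ in turn. If $x_j$ is in the interior of a path that is already selected, select the path of the base of $x_j$. Otherwise select the paths of its two side edges.

No path selected at step $j$ or later has $x_j$ in its interior. So each tip is used exactly once: it is either an interior vertex of one selected path, or the common end of its two side paths. The other neighbours of $v$ lie outside $R$, and so are in no interior. Thus each edge of $Q_c$ has been replaced by a path of colour $c$, and the resulting cycles are vertex-disjoint and cover $N(v)$.
\end{proof}

\section{Absorbers}\label{sec_absorbers}

Let $1\le k<s$. An \emph{$(s,k)$-absorber} in a graph $F$ is a pair $(H,X)$ of vertex sets, with $X\subseteq H$ and $|X|=s$, such that $F[H\setminus Z]$ is Hamiltonian for every $Z\subseteq X$ with $|Z|=k$.

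Absorption entered this area in \cite{egp}, and Haxell \cite{haxell} developed a bipartite version. The use of a matching that survives the deletion of any fixed number of vertices from a flexible set is familiar from work of Montgomery \cite{mont}. We need absorbers whose size depends polynomially on the density.

\begin{lem}\label{lem_absorber}
Let $F$ be a graph on $N$ vertices with at least $pN^2$ edges, where $p>0$. Let $k,s$ be integers with $1\le k<s\le10^{-6}p^4N$. Then $F$ has an $(s,k)$-absorber $(H,X)$ with $|H|\le pN$.
\end{lem}

\begin{proof}
Put $q=\lceil40s/p^2\rceil$. Note that $q\le10^{-4}p^2N$ and $\sqrt N\le10^{-3}p^2N$.

Call a pair of vertices \emph{rich} if it has at least $p^2N$ common neighbours. The numbers of common neighbours of all ordered pairs, including equal ones, add up to $\sum_u|N(u)|^2\ge4p^2N^3$. So at least $3p^2N^2$ ordered pairs are rich, and hence so are at least $p^2N^2$ unordered pairs of distinct vertices.

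Let $T$ be a uniformly random set of $q$ vertices. The number of common neighbours in $T$ of a rich pair has mean at least $40s$, and its variance is at most its mean. By Chebyshev's inequality, it is less than $s$ with probability at most $1/10$. The pair meets $T$ with probability at most $2q/N\le1/10$. So we can fix $T$ such that at least $p^2N^2/2$ rich pairs avoid $T$ and have at least $s$ common neighbours in $T$.

As $p^2N^2/2>100N(2\sqrt N+q)$, Corollary~\ref{cor_bs} gives a cycle $(y_1\dots y_{2q})$ in the graph formed by these pairs. Let $T_j$ be the common neighbourhood of $y_j$ and $y_{j+1}$ in $T$, with indices modulo $2q$. For $J\subseteq[2q]$, write $T_J=\bigcup_{j\in J}T_j$.

Choose a minimal non-empty $J$ with $|T_J|\le|J|+k$. There is one, because $[2q]$ has this property. By minimality, and since $|T_j|\ge s\ge k+1$ for all $j$, we have $|T_J|=|J|+k$, and $|T_{J'}|\ge|J'|+k$ for every non-empty $J'\subseteq J$. By Hall's theorem, whenever $k$ vertices are removed from $T_J$, the remaining ones can be labelled $z_j$, $j\in J$, so that $z_j\in T_j$.

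For $j\notin J$, fix distinct common neighbours $z_j$ of $y_j$ and $y_{j+1}$ outside $T\cup\{y_1,\dots,y_{2q}\}$. This is possible because the pairs are rich and $p^2N\ge5q$. Let $H$ consist of these vertices, the vertices $y_j$ and the set $T_J$. Let $X$ be any subset of $T_J$ of size $s$. Then $|H|\le5q\le pN$, and after removing any $k$ vertices of $X$ we have the Hamilton cycle $(y_1z_1\dots y_{2q}z_{2q})$.
\end{proof}

\section{Proof of Theorem \ref{thm_step}}\label{sec_step}

Let $G$ be a locally $r$-coloured graph with at least one vertex, where $r\ge2$.

\subsection{Choosing the scale}

For a non-empty set $S$ of vertices, let $\ell(S)\ge1$ be the largest order of a monochromatic cycle in $G[S]$. Put $\gamma=1/(14\log r)$. We make two extremal choices.
\begin{itemize}
\item Let $U\subseteq V(G)$ be a non-empty set maximising $|U|^{1+\gamma}/\ell(U)$. Write $n=|U|$ and $\ell=\ell(U)$.
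\item Let $U'\subseteq U$ be a non-empty set maximising $|U'|^2/(\Delta(G[U'])+1)$. Write $n'=|U'|$ and $D=\Delta(G[U'])+1$.
\end{itemize}
Define
\[
a=\frac{n'}D\ge1,\qquad f=\frac{12r\ell a}n,\qquad L=\lceil10^6rf\rceil .
\]
By Observation~\ref{obs_local} and Theorem~\ref{thm_eg}, the graph $G[U]$ has average degree at most $r\ell$. So at least $n/2$ of its vertices have degree at most $2r\ell$, and the choice of $U'$ gives $(n')^2/D\ge n^2/(12r\ell)$. It follows that
\begin{equation}\label{eq_f}
f\ge\frac n{n'}\ge1\qquad\text{and}\qquad\frac{r\ell}D=\frac{fn}{12n'}\le f^2.
\end{equation}

\begin{claim}\label{claim_greedy}
For every $S\subseteq V(G)$, there are at most $10^9ar\log r$ disjoint monochromatic cycles in $G[S]$ that cover all but at most $n/L^{14}$ vertices of $S$.
\end{claim}

\begin{proof}
Repeatedly remove a longest monochromatic cycle, and let $s_i$ be the number of vertices left after $i$ steps. By the choice of $U$, we have $s_i-s_{i+1}\ge\ell(s_i/n)^{1+\gamma}$. If $s_{i+1}>0$, convexity gives
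\[
s_{i+1}^{-\gamma}-s_i^{-\gamma}\ge\gamma s_i^{-1-\gamma}(s_i-s_{i+1})\ge\gamma\ell n^{-1-\gamma}.
\]
So if $s_i>n/L^{14}$, then $i\le nL^{14\gamma}/(\gamma\ell)$. Since $L\le2\cdot10^6rf$ and $14\gamma=1/\log r\le1$, we have $L^{14\gamma}\le4\cdot10^6f$. Also $nf/\ell=12ar$. Hence $i\le7\cdot10^8ar\log r$, and the claim follows.
\end{proof}

Suppose that $D<L^8$. Then $n/L^{14}\le n'/L^8<a$ by \eqref{eq_f}. Using Claim~\ref{claim_greedy} and single vertices, we can partition all of $G$ into at most $10^9ar\log r+a$ monochromatic cycles. As $G[U']$ has an independent set of size at least $n'/D=a$, we are done in this case.

From now on we assume that $D\ge L^8$, and we put
\[
k=\lfloor D/L^8\rfloor\ge\frac{D}{2L^8},\qquad s=L^2k\le\frac D{L^6}.
\]

\subsection{Setting aside the absorbers}

An absorber is \emph{monochromatic} if it is an absorber in one of the colour classes.

\begin{claim}\label{claim_abs}
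Every $S\subseteq U'$ with $|S|\ge n'/2$ contains a monochromatic $(s,k)$-absorber $(H,X)$ with $|H|\le D$.
\end{claim}

\begin{proof}
Let $d$ be the average degree of $G[S]$. At least $n'/4$ vertices have degree at most $2d$ in $G[S]$. By the choice of $U'$ we get $2d+1\ge D/16$, so $d\ge D/64$.

By Observation~\ref{obs_local} and Lemma~\ref{lem_dfs}, the graph $G[S]$ has a monochromatic subgraph on $N\le2\ell$ vertices with average degree at least $D/(384r)$. This subgraph has at least $pN^2$ edges, where $p=D/(800rN)$. By \eqref{eq_f} we have $p\ge1/(1600f^2)$, and so
\[
10^{-6}p^4N=\frac{10^{-6}p^3D}{800r}\ge\frac D{10^{19}rf^6}\ge\frac D{L^6}\ge s.
\]
Now apply Lemma~\ref{lem_absorber}, noting that $pN\le D$.
\end{proof}

Let $m_0=\lceil a/1000\rceil$. We choose disjoint monochromatic $(s,k)$-absorbers $(H_i,X_i)$ in $U'$, for $i=1,\dots,m_0$ in turn, with $|H_i|\le D$. After each choice, we let $B_i\subseteq X_i$ consist of $k$ vertices of smallest degree in $G[X_i]$. We require that
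\begin{equation}\label{eq_sparse}
\text{each vertex of $H_i$ has at most $\tfrac k{100}$ neighbours in $\textstyle\bigcup_{j<i}B_j$ and at most $\tfrac s{100}$ in $\textstyle\bigcup_{j<i}X_j$.}
\end{equation}
This is possible by Claim~\ref{claim_abs}. Indeed, the earlier absorbers occupy at most $(i-1)D\le n'/1000$ vertices. Since $\Delta(G[U'])<D$, each of the two conditions excludes at most $100(i-1)D\le n'/10$ vertices of $U'$.

By \eqref{eq_sparse}, we have $\sum_i\sum_{j\ne i}e(B_j,X_i)\le m_0ks/50$. So at least half of the indices $i$ satisfy $\sum_{j\ne i}e(B_j,X_i)\le ks/25$. We keep only these absorbers, and renumber them $1,\dots,m$ in the same order. Then $a/2000\le m\le a$. Define the reservoir
\[
A=B_1\cup\dots\cup B_m,\qquad\text{so that}\qquad|A|=mk\ge\frac{n'}{4000L^8}\ge\frac n{L^9}.
\]
Call an index $i\in[m]$ \emph{sparse} if $e(B_i,X_i)\le ks/100$, and \emph{dense} otherwise. Then
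\begin{equation}\label{eq_load}
e(A,X_i)\le ks/20\qquad\text{for every sparse }i.
\end{equation}

In the end, exactly $k$ vertices have to be removed from each $X_i$. For dense indices, the next claim lets us make up any shortfall.

\begin{claim}\label{claim_dense}
If $i$ is dense and $0\le t\le k$, then some set of exactly $t$ vertices in $X_i\setminus B_i$ can be partitioned into at most two monochromatic cycles.
\end{claim}

\begin{proof}
By the choice of $B_i$, every vertex of $X_i\setminus B_i$ has more than $s/100$ neighbours in $X_i$. So $G[X_i\setminus B_i]$ has minimum degree at least $s/100-k\ge s/200$. By Observation~\ref{obs_local}, it has a monochromatic subgraph with $N\le s$ vertices and at least $Ns/(400r)$ edges. As $s=L^2k\ge L^2$, we have
\[
100(2\sqrt N+k)\le300s/L<s/(400r).
\]
By Corollary~\ref{cor_bs}, this subgraph contains a cycle on $2\lfloor t/2\rfloor$ vertices (for $t\le3$, take an edge or the empty set). Add a single vertex if $t$ is odd.
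\end{proof}

Apply Claim~\ref{claim_greedy} to $V(G)\setminus(H_1\cup\dots\cup H_m)$. Let $\mathcal C_1$ be the resulting family of cycles, and let $W$ be the part of this set which they leave uncovered. Then
\begin{equation}\label{eq_W}
|W|\le n/L^{14}\le|A|/L^5.
\end{equation}

\subsection{Choosing the independent set}

Let $h=\lceil m/10\rceil$, and choose $v_1,\dots,v_h\in A$ uniformly and independently. We build a family $\mathcal C_2$ of disjoint monochromatic cycles in $G[A,W]$, in $h$ steps.

Let $A_j$ and $W_j$ be the sets of vertices of $A$ and $W$ that are uncovered before step $j$. Step $j$ \emph{succeeds} if $v_j\in A_j$ and $N(v_j)\cap W_j$ can be covered by at most $r$ disjoint monochromatic cycles in $G[A_j,W_j]$. In that case we add such cycles to $\mathcal C_2$, each of them meeting $W_j$, chosen by a rule that depends only on $v_1,\dots,v_j$. Otherwise we do nothing.

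A cycle of $G[A,W]$ that meets $W$ has no more vertices in $A$ than in $W$. So $|A\setminus A_j|\le|W|$ for all $j$. By Theorem~\ref{thm_nbhd} and \eqref{eq_W}, whatever $v_1,\dots,v_{j-1}$ are, step $j$ fails with probability at most
\begin{equation}\label{eq_fail}
(10^{16}r^5+1)|W|/|A|\le1/10.
\end{equation}

For sparse indices, we shall make up the shortfall by leaving some vertices of $X_i$ uncovered. These must have no neighbours in $I$, which explains the last condition in the next claim. The rule used to enforce it, which compares an item only with smaller items, comes from rounding algorithms for sparse packing problems \cite{cqt}.

\begin{claim}\label{claim_I}
For some outcome, there is an independent set $I$ of at least $h/2$ vertices $v_j$, all from successful steps, such that $|N(I)\cap X_i|\le3s/4$ for every sparse $i$.
\end{claim}

\begin{proof}
For sparse $i$, put $u_{ij}=|N(v_j)\cap X_i|/s$. Discard $j\in[h]$ if one of the following holds.
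\begin{enumerate}
\item[(a)] Step $j$ fails.
\item[(b)] For some $j'\ne j$, the vertices $v_j$ and $v_{j'}$ are adjacent or lie in the same set $B_i$.
\item[(c)] For some sparse $i$, the sum of the values $u_{ij'}$, over all $j'\in[h]$ with $u_{ij'}\le u_{ij}$, exceeds $3/4$.
\end{enumerate}
Let $I$ consist of the vertices $v_j$ for which $j$ is not discarded. By (b), these vertices are distinct and independent. For sparse $i$, applying (c) to the surviving $j$ with the largest $u_{ij}$ shows that $|N(I)\cap X_i|\le3s/4$. It remains to show that each $j$ is discarded with probability at most $1/2$.

By \eqref{eq_fail}, (a) has probability at most $1/10$. By \eqref{eq_sparse}, there are at most $mk^2/100$ edges between different sets $B_i$. So (b) has probability at most $(h-1)\big(\frac1m+\frac1{50m}\big)\le1/5$.

For (c), fix a sparse $i$. By \eqref{eq_load}, we have $\E u_{ij'}\le1/(20m)$ for every $j'$. Condition on $v_j$ and write $u=u_{ij}$. We show that (c) holds for this $i$ with probability at most $4u$. This is trivial if $u\ge1/4$. Otherwise (c) requires $S>1/2$, where
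\[
S=\sum_{j'\ne j}u_{ij'}\,\mathbf 1[u_{ij'}\le u].
\]
The summands are independent and lie in $[0,u]$, and $\E S\le1/20$. So $S$ has variance at most $u/20$, and Chebyshev's inequality gives $\Prob(S>1/2)\le(u/20)/0.45^2\le4u$. Averaging over $v_j$ and summing over $i$, we find that (c) has probability at most $4m/(20m)=1/5$.

The three bounds add up to $1/2$, as required.
\end{proof}

Fix an outcome and a set $I$ as in Claim~\ref{claim_I}. Then $|I|\ge m/20\ge a/40000$, and in particular $I$ is non-empty.

\subsection{Completing the cover}

For $i\in[m]$, let $Z_i$ be the set of vertices of $H_i$ covered by $\mathcal C_2$. Then $Z_i\subseteq B_i$, so $|Z_i|\le k$. We choose a set $Z_i'\subseteq X_i\setminus B_i$ of size $k-|Z_i|$, as follows.
\begin{itemize}
\item If $i$ is dense, we take $Z_i'$ from Claim~\ref{claim_dense} and partition it into at most two monochromatic cycles.
\item If $i$ is sparse, we take $Z_i'$ disjoint from $N(I)$ and leave it uncovered. This is possible because $|X_i\setminus(B_i\cup N(I))|\ge s/4-k\ge k$.
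\end{itemize}
In both cases $H_i\setminus(Z_i\cup Z_i')$ is the vertex set of a monochromatic cycle, by the definition of an absorber. Let $\mathcal C_3$ be the family of the at most $3m$ cycles obtained in this way.

The cycles in $\mathcal C_1\cup\mathcal C_2\cup\mathcal C_3$ are vertex-disjoint. An uncovered vertex lies either in $W$ or in a set $Z_i'$ with $i$ sparse. It is not in $I$, because $I\subseteq A$. It is not in $N(I)$ either: for vertices of $W$ this holds because the steps belonging to $I$ succeeded, and for the others by the choice of $Z_i'$. So $I\cup N(I)$ is covered. The number of cycles is at most
\[
10^9ar\log r+rh+3m\le2\cdot10^9ar\log r\le10^{14}|I|\,r\log r.
\]
This proves Theorem~\ref{thm_step}, and with it Theorem~\ref{thm_main}.\qed

\section{Concluding Remarks}\label{sec_conclusion}

We have determined $c(r,\alpha)$ up to an absolute constant factor, and we have not tried to make this factor small. A natural repair of S\'ark\"ozy's conjecture would say that disjoint cliques are asymptotically extremal. Is it true that $c(r,\alpha)=(1+o(1))\,\alpha\cdot c(r,1)$ as $r\to\infty$, uniformly in $\alpha$?

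The number of cycles in Theorem~\ref{thm_nbhd} cannot be reduced. To see this, take a complete bipartite graph with $|W|=r$, and give the edges at each vertex of $W$ their own colour. On the other hand, we do not expect the factor $r^5$ to be optimal. It would be interesting to know whether the number of exceptional vertices is always $O(r|W|)$.

\begin{thebibliography}{99}
\small

\bibitem{alwz} R.~Alweiss, S.~Lovett, K.~Wu and J.~Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. \textbf{194} (2021), 795--815.

\bibitem{bfhn} Y.~Babichenko, M.~Feldman, R.~Holzman and V.~V.~Narayan, \emph{Fair division via quantile shares}, Proceedings of STOC 2024.

\bibitem{bbggs} J.~Balogh, J.~Bar\'at, D.~Gerbner, A.~Gy\'arf\'as and G.~N.~S\'ark\"ozy, \emph{Partitioning 2-edge-colored graphs by monochromatic paths and cycles}, Combinatorica \textbf{34} (2014), 507--526.

\bibitem{bk} A.~A.~Bencz\'ur and D.~R.~Karger, \emph{Randomized approximation schemes for cuts and flows in capacitated graphs}, SIAM J. Comput. \textbf{44} (2015), 290--319.

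\bibitem{bt} S.~Bessy and S.~Thomass\'e, \emph{Partitioning a graph into a cycle and an anticycle, a proof of Lehel's conjecture}, J. Combin. Theory Ser. B \textbf{100} (2010), 176--180.

\bibitem{bs} J.~A.~Bondy and M.~Simonovits, \emph{Cycles of even length in graphs}, J. Combin. Theory Ser. B \textbf{16} (1974), 97--105.

\bibitem{cqt} C.~Chekuri, K.~Quanrud and M.~R.~Torres, \emph{$\ell_1$-sparsity approximation bounds for packing integer programs}, Proceedings of IPCO 2019.

\bibitem{cs} D.~Conlon and M.~Stein, \emph{Monochromatic cycle partitions in local edge colorings}, J. Graph Theory \textbf{81} (2016), 134--145.

\bibitem{dp} F.~Di Braccio and V.~Patel, \emph{Monochromatic cycle partitions of $r$-edge-coloured graphs with high minimum degree}, arXiv:2601.22117.

\bibitem{dirac} G.~A.~Dirac, \emph{Some theorems on abstract graphs}, Proc. London Math. Soc. \textbf{2} (1952), 69--81.

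\bibitem{eg} P.~Erd\H{o}s and T.~Gallai, \emph{On maximal paths and circuits of graphs}, Acta Math. Acad. Sci. Hungar. \textbf{10} (1959), 337--356.

\bibitem{egp} P.~Erd\H{o}s, A.~Gy\'arf\'as and L.~Pyber, \emph{Vertex coverings by monochromatic cycles and trees}, J. Combin. Theory Ser. B \textbf{51} (1991), 90--95.

\bibitem{grss} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, \emph{An improved bound for the monochromatic cycle partition number}, J. Combin. Theory Ser. B \textbf{96} (2006), 855--873.

\bibitem{onesided} A.~Gy\'arf\'as, M.~Ruszink\'o, G.~N.~S\'ark\"ozy and E.~Szemer\'edi, \emph{One-sided coverings of colored complete bipartite graphs}, Topics in Discrete Mathematics, Springer, 2006, 133--144.

\bibitem{haxell} P.~E.~Haxell, \emph{Partitioning complete bipartite graphs by monochromatic cycles}, J. Combin. Theory Ser. B \textbf{69} (1997), 210--218.

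\bibitem{kllp} D.~Kor\'andi, R.~Lang, S.~Letzter and A.~Pokrovskiy, \emph{Minimum degree conditions for monochromatic cycle partitioning}, J. Combin. Theory Ser. B \textbf{146} (2021), 96--123.

\bibitem{kriv} M.~Krivelevich, \emph{Long cycles in locally expanding graphs, with applications}, Combinatorica \textbf{39} (2019), 135--151.

\bibitem{ls} R.~Lang and M.~Stein, \emph{Local colourings and monochromatic partitions in complete bipartite graphs}, European J. Combin. \textbf{60} (2017), 42--54.

\bibitem{letzter} S.~Letzter, \emph{Monochromatic cycle partitions of $2$-coloured graphs with minimum degree $3n/4$}, arXiv:1502.07736.

\bibitem{lw} H.~Li and L.~Wang, \emph{Superlinear lower bounds for monochromatic path partitions}, arXiv:2608.09895.

\bibitem{mont} R.~Montgomery, \emph{Spanning trees in random graphs}, Adv. Math. \textbf{356} (2019), 106793.

\bibitem{pok} A.~Pokrovskiy, \emph{Partitioning edge-coloured complete graphs into monochromatic cycles and paths}, J. Combin. Theory Ser. B \textbf{106} (2014), 70--97.

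\bibitem{posa} L.~P\'osa, \emph{On the circuits of finite graphs}, Magyar Tud. Akad. Mat. Kutat\'o Int. K\"ozl. \textbf{8} (1963), 355--361.

\bibitem{sarkozy} G.~N.~S\'ark\"ozy, \emph{Monochromatic cycle partitions of edge-colored graphs}, J. Graph Theory \textbf{66} (2011), 57--64.

\bibitem{sarkozylocal} G.~N.~S\'ark\"ozy, \emph{Monochromatic partitions in local edge colorings}, Acta Math. Hungar. \textbf{161} (2020), 412--421.

\end{thebibliography}

\end{document}
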